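\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\begin{document}

\title[A short proof of the Duffin--Schaeffer Conjecture]
{A short proof of the Duffin--Schaeffer Conjecture,\\
with or without extra divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Haynes, Pollington and Velani proved the Duffin--Schaeffer Conjecture
under an extra divergence hypothesis. We give a short, self-contained
proof of their theorem. The approximating intervals are dilated by a
factor $t$, and the variance of their counting function is compared with
its mean, on average over all $t>0$. M\"obius inversion shows that every
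error term has a favourable sign. No sieve, zero-one law or estimate for
primes is used. The extra divergence turns out to be unnecessary, so the
same argument proves the full conjecture, which is a theorem of
Koukoulopoulos and Maynard.
\end{abstract}

\maketitle

\section{Introduction}

We write $\varphi$ for Euler's function, $\mu$ for the M\"obius function
and $\lambda$ for Lebesgue measure on $\R/\Z$. The letter $p$ is reserved
for primes. For $n\in\N$ put
\[
\Q_n:=\{a/n \,:\, a\in\Z,\ (a,n)=1\}.
\]
Thus $\Q_1=\Z$, and $\Q_n$ has $\varphi(n)$ elements modulo $1$.

Given $\psi:\N\to[0,\infty)$, set $\delta_n:=\psi(n)/n$ and consider the
subsets of $\R/\Z$
\[
\E_n:=\bigcup_{u\in\Q_n}(u-\delta_n,\,u+\delta_n)
\qquad\text{and}\qquad
W(\psi):=\bigcap_{k\ge1}\ \bigcup_{n\ge k}\E_n .
\]
Duffin and Schaeffer \cite{DS} conjectured that $W(\psi)$ has full measure
whenever
\begin{equation}\label{div}
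\sum_{n\in\N}\frac{\psi(n)}{n}\,\varphi(n)=\infty .
\end{equation}
The subject of this note is the main theorem of Haynes, Pollington and
Velani \cite{HPV}, which reaches this conclusion from a stronger
hypothesis. Let $f(0):=0$, let $f(x):=1$ for $x\ge1$, and let
\[
f(x):=x\exp\left(\frac{\log x}{2\log(-\log x)}\right)
\qquad\text{for } 0<x<1 .
\]
(At $x=1/e$, where the formula is undefined, any nonnegative value may be
assigned.)

\begin{theorem}[Haynes, Pollington and Velani]\label{thmHPV}
If $\psi:\N\to[0,\infty)$ satisfies
\begin{equation}\label{extradiv}
\sum_{n\in\N}f\left(\frac{\psi(n)}{n}\right)\varphi(n)=\infty ,
\end{equation}
then $\lambda(W(\psi))=1$.
\end{theorem}

\noindent We obtain this from an explicit inequality for finite unions of
the sets $\E_n$.

\begin{theorem}\label{thmcover}
Let $\psi:\N\to[0,\infty)$, let $S\subset\N$ be finite, and suppose that
\[
M:=2\sum_{n\in S}\frac{\psi(n)}{n}\,\varphi(n)>1 .
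\]
Then
\[
\lambda\Big(\bigcup_{n\in S}\E_n\Big)\ \ge\ 1-\frac{2}{\sqrt M-1}\, .
\]
\end{theorem}

\noindent Since $f$ does not appear here, the conjecture itself follows
with no further work. It was first proved in \cite{KM}.

\begin{corollary}[Koukoulopoulos and Maynard]\label{corDS}
If $\psi:\N\to[0,\infty)$ satisfies \eqref{div}, then
$\lambda(W(\psi))=1$.
\end{corollary}

A weaker form of Theorem \ref{thmHPV} is due to Harman
\cite[Theorem 3.7(iii)]{Harman}. The shortest earlier proof of Theorem
\ref{thmHPV} known to us is that of Beresnevich, Harman, Haynes and Velani
\cite{BHHV}, who also relaxed the hypothesis. It was relaxed further in
\cite{ALMTZ} and \cite{Aist}. Like \cite{HPV}, these three papers rest on
four substantial results: the overlap estimate of Pollington and Vaughan
\cite{PV}, which is proved by a sieve; the Erd\H{o}s--Vaaler theorem
\cite{Vaaler}, for small values of $\psi$; Theorem 2 of \cite{PV}, for
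large values of $\psi$; and Gallagher's zero-one law \cite{Gallagher}. The
proof of the full conjecture in \cite{KM}, and its simplification by
Hauke-Treuer, Vazquez and Walker \cite{HVW}, combine the overlap estimate
with a structural study of sets of integers having many large common
divisors. We use none of these results. The only arithmetic needed below
is M\"obius inversion, the identity $\sum_{j\mid q}\varphi(j)=q$ and the
Chinese remainder theorem.

The idea of averaging a second moment over rescalings of $\psi$ comes from
\cite{BHHV}. Aistleitner, Lachmann, Munsch, Technau and Zafeiropoulos
\cite{ALMTZ} refined it by averaging before estimating the overlaps. Both
papers use finitely many contractions $e^{-k}\psi$, and the extra
divergence pays for the contraction. The point which appears to be new is
that, if one integrates over \emph{all} dilations $t\psi$, $0<t<\infty$,
against a suitable power of $t$, then any two distinct denominators have
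nonpositive covariance. There is then no overlap left to estimate. Other
antecedents of the argument are described in \S\ref{secfinal}.

\section{Preliminaries for Theorem \ref{thmcover}}\label{secprelim}

A right-endpoint Riemann sum of a decreasing function is at most its
integral. The first lemma says that sums over reduced fractions inherit
this property once the scale is averaged.

\begin{lemma}\label{lemsign}
Let $w:\R\to[0,\infty)$ be even, compactly supported and nonincreasing on
$[0,\infty)$, and let $I:=\int_\R w(y)\dd y$. For $q\in\N$ and $t>0$ put
\[
R_q(t):=\sum_{z\in\Q_q\setminus\{0\}}w(z/t)\ -\ \varphi(q)\,I\,t .
\]
Then
\[
\int_0^\infty R_q(t)\,t^{-3/2}\dd t\ \le\ 0,
\]
and the integral converges absolutely.
\end{lemma}

\begin{proof}
For $q=1$ we have
\[
R_1(t)=2\sum_{k\ge1}\Big(w(k/t)-\int_{k-1}^{k}w(y/t)\dd y\Big).
\]
The $k$th summand lies between $w(k/t)-w((k-1)/t)$ and $0$, so
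$-2w(0)\le R_1(t)\le0$. Also $R_1(t)\ge-It$, because $w\ge0$. These bounds
give both assertions for $q=1$.

In general, $\frac1q\Z$ is the disjoint union of the sets $\Q_j$ with
$j\mid q$, and $\sum_{j\mid q}\varphi(j)=q$. Hence
$\sum_{j\mid q}R_j(t)=R_1(qt)$, and M\"obius inversion gives
\[
R_q(t)=\sum_{j\mid q}\mu(q/j)\,R_1(jt).
\]
Absolute convergence follows. Replacing $t$ by $t/j$ in the $j$th term, we
get
\[
\int_0^\infty R_q(t)\,t^{-3/2}\dd t
=\Big(\sum_{j\mid q}\mu(q/j)\sqrt j\Big)
\int_0^\infty R_1(t)\,t^{-3/2}\dd t .
\]
The sum in parentheses equals $\sqrt q\,\prod_{p\mid q}(1-p^{-1/2})$,
which is positive.
\end{proof}

As in \cite{PV}, we shall sort pairs of fractions by their difference. We
need no formula for the multiplicities, only the following symmetry.

\begin{lemma}\label{lemdiff}
Fix $m,n\in\N$, and for $z\in\Q$ let
\[
r(z):=\#\{u\in\Q_m\cap[0,1) \,:\, u+z\in\Q_n\}.
\]
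Then $r$ takes a constant value $r_q$ on each set $\Q_q$, and $r_q=0$
unless $q\mid mn$. Moreover
\begin{equation}\label{rq}
\sum_{q\mid mn}r_q\,\varphi(q)=\varphi(m)\varphi(n)
\qquad\text{and}\qquad
r_1=\begin{cases}\varphi(n)&\text{if } m=n,\\
0&\text{if } m\ne n.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Work modulo $1$, so that $r(z)$ counts the pairs
$(u,v)\in(\Q_m/\Z)\times(\Q_n/\Z)$ with $v-u\equiv z$. The denominator of
such a difference divides $mn$. If $q\mid mn$ and $z,z'\in\Q_q$, then
$z'\equiv kz$ for some integer $k$ coprime to $q$. By the Chinese
remainder theorem we may take $k$ coprime to $mn$. Multiplication by $k$
then permutes both $\Q_m/\Z$ and $\Q_n/\Z$, so $r(z')=r(z)$. The first
formula in \eqref{rq} counts all pairs $(u,v)$, and the second counts
those with $u\equiv v$.
\end{proof}

\section{Proof of Theorems \ref{thmHPV} and \ref{thmcover}}\label{secproof}

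\subsection{Proof of Theorem \ref{thmcover}}
For $x\in\R$ and $t>0$ define
\[
F_n(x,t):=\#\{u\in\Q_n \,:\, |x-u|<t\delta_n\},
\qquad
F(x,t):=\sum_{n\in S}F_n(x,t).
\]
These functions have period $1$ in $x$. They count intervals with
multiplicity, so for every $t>0$ their means over a period are
$2\delta_n\varphi(n)t$ and $Mt$ respectively. The variance of $F$ is
\[
V(t):=\int_0^1\big(F(x,t)-Mt\big)^2\dd x
=\int_0^1F(x,t)^2\dd x-M^2t^2 .
\]
There are two steps. The first shows that, on average over $t$, the
variance is at most the mean. The second shows that this leaves little
room for points outside the sets $\E_n$.

\vspace*{1ex}

\emph{Step 1.} We claim that
\begin{equation}\label{key}
\int_0^\infty\big(V(t)-Mt\big)\,t^{-5/2}\dd t\ \le\ 0,
\end{equation}
the integral being absolutely convergent.

Fix $m,n\in S$, and let $w(y)$ be the length of
$(-\delta_m,\delta_m)\cap(y-\delta_n,y+\delta_n)$. This function satisfies
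the hypotheses of Lemma \ref{lemsign}, with
\[
I=4\delta_m\delta_n\qquad\text{and}\qquad w(0)=2\min\{\delta_m,\delta_n\}.
\]
The intervals with centres $u$, $v$ and radii $t\delta_m$, $t\delta_n$
meet in a set of length $t\,w((v-u)/t)$. By periodicity and Lemma
\ref{lemdiff},
\[
\int_0^1F_m(x,t)F_n(x,t)\dd x
=t\sum_{u\in\Q_m\cap[0,1)}\ \sum_{v\in\Q_n}w\Big(\frac{v-u}{t}\Big)
=t\sum_{q\mid mn}r_q\sum_{z\in\Q_q}w(z/t).
\]
Separate the term $z=0$, insert the definition of $R_q$ and use
\eqref{rq}. The result is
\begin{equation}\label{pair}
\int_0^1F_m(x,t)F_n(x,t)\dd x
=r_1w(0)\,t+4\delta_m\delta_n\varphi(m)\varphi(n)\,t^2
+t\sum_{q\mid mn}r_qR_q(t).
\end{equation}
Now sum over $m,n\in S$. The first term on the right equals
$2\delta_n\varphi(n)t$ if $m=n$ and vanishes otherwise, so it contributes
$Mt$. The second term contributes $M^2t^2$. Displaying the dependence of
$r_q$ and $R_q$ on the pair $m,n$, we are left with
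\[
V(t)-Mt=t\sum_{m,n\in S}\ \sum_{q\mid mn}r_q^{(m,n)}R_q^{(m,n)}(t).
\]
This is a finite sum with coefficients $r_q^{(m,n)}\ge0$, so \eqref{key}
follows from Lemma \ref{lemsign}.

\vspace*{1ex}

\emph{Step 2.} Let $\eta:=1-\lambda\big(\bigcup_{n\in S}\E_n\big)$. We
have
\[
V(t)-Mt\ \ge\
\begin{cases}
-M^2t^2&\text{if } 0<t\le1/M,\\
\eta M^2t^2-Mt&\text{if } 1/M<t\le1,\\
-Mt&\text{if } t>1.
\end{cases}
\]
The first bound holds because $F$ is integer valued, so that $F^2\ge F$.
The second holds because, for $t\le1$, the function $F(\cdot,t)$ vanishes
outside $\bigcup_{n\in S}\E_n$. The third says that $V(t)\ge0$. Inserting
these bounds in \eqref{key} gives
\begin{align*}
0\ &\ge\ -M^2\int_0^{1/M}t^{-1/2}\dd t
+\eta M^2\int_{1/M}^{1}t^{-1/2}\dd t
-M\int_{1/M}^{\infty}t^{-3/2}\dd t\\
&=\ -2M^{3/2}+2\eta M^{3/2}\big(\sqrt M-1\big)-2M^{3/2}.
\end{align*}
Therefore $\eta\le2/(\sqrt M-1)$. \hfill$\Box$

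\subsection{Proof of Corollary \ref{corDS}}
Fix $k$ and apply Theorem \ref{thmcover} with $S=\{k,\dots,N\}$. By
\eqref{div}, $M\to\infty$ as $N\to\infty$. Hence $\bigcup_{n\ge k}\E_n$
has measure $1$ for every $k$, and so does the countable intersection
$W(\psi)$. \hfill$\Box$

\subsection{Proof of Theorem \ref{thmHPV}}
Suppose that the series in \eqref{div} converges. Then $\psi(n)/n\to0$.
Since $f(x)\le x$ for $0\le x<1/e$, the series in \eqref{extradiv}
converges as well. Thus \eqref{extradiv} implies \eqref{div}, and
Corollary \ref{corDS}, which we have just proved, applies. \hfill$\Box$

\vspace*{2ex}

\noindent\emph{Remark.} It is well known that $\lambda(\E_m\cap\E_n)$ can
exceed $\lambda(\E_m)\lambda(\E_n)$ by an unbounded factor, even for
$m\ne n$. The proof does not rule this out. Rather, \eqref{pair} and Lemma
\ref{lemsign} show that an excess at some scales is offset by a deficit at
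others, and Step 2 limits the total deficit over all pairs, because neither
$V$ nor $F^2-F$ can be negative. It is essential that the fractions are
reduced. Otherwise the term $r_1w(0)t$ in \eqref{pair} would survive when
$m\neq n$.

\section{Concluding comments}\label{secfinal}

Nothing in this section is needed for the proofs above. Lemma
\ref{lemsign} is an elementary form of the fact that $\zeta(1/2)<0$.
Indeed, for sufficiently regular $w$, M\"untz's formula
\cite[\S2.11]{Titchmarsh} evaluates the integral for $q=1$ as
$2\zeta(1/2)\int_0^\infty w(y)y^{-1/2}\dd y$.

Inequality \eqref{key} was suggested by a classical argument from the
equidistribution theory of algebraic numbers; see Bilu \cite{Bilu} and
Pritsker \cite{Pritsker}. A product of distinct cyclotomic polynomials has
a nonzero integer discriminant. Its roots therefore have nonpositive
logarithmic energy, and this forces them to be well distributed when the
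degree is large. When the $\delta_n$ are all equal, \eqref{key} is the
analogous statement with $-\log|x|$ replaced by the Riesz kernel
$|x|^{-1/2}$, made periodic with mean zero. That Riesz energy controls the
variance of counting functions is familiar in the theory of point
processes; see for instance \cite[\S4.3]{Leble}.

The exponent $1/2$ was chosen only for convenience. For any $0<s<1$ the
proof of Lemma \ref{lemsign} works with the weight $t^{-1-s}$, since
$\prod_{p\mid q}(1-p^{-s})>0$. Thus \eqref{key} holds with the weight
$t^{-2-s}$, and Step 2 becomes
\[
0\ \ge\ -\frac{M^{1+s}}{1-s}+\eta\,\frac{M^2-M^{1+s}}{1-s}
-\frac{M^{1+s}}{s},
\qquad\text{that is,}\qquad
\eta\le\frac{1}{s\,(M^{1-s}-1)}\, .
\]
For $M>e$ the choice $s=1/\log M$ gives
\begin{equation}\label{logbound}
\lambda\Big(\bigcup_{n\in S}\E_n\Big)\ \ge\ 1-\frac{e\log M}{M-e}\, .
\end{equation}
The order of this error term is best possible apart from the logarithm. To
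see this, take $S=\{2,\dots,N\}$ and $\delta_n=1/(2N)$. Then
$M\sim3N/\pi^2$, while the interval of length $1/N$ centred at $0$ is left
uncovered.

\begin{problem}
Decide whether the error term in \eqref{logbound} can be replaced by
$O(1/M)$, uniformly in $S$ and $\psi$.
\end{problem}

\end{document}
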